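\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tpsi}{\tilde\psi}

\title{Admissibility of confidence sets for a multivariate normal mean
and recurrence of Brown's diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the confidence procedures for a $p$-variate normal mean that
are admissible in terms of coverage probability and expected volume. For
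$p\ge2$, a procedure with constant coverage and bounded expected volume is
admissible if and only if it inverts the most powerful tests against the
marginal density of a possibly improper prior whose Brown diffusion is
recurrent. The same holds for every Lipschitz coverage function bounded away
from zero and one. Thus, at each confidence level, the admissible exact
procedures of bounded expected volume correspond one to one to the admissible
point estimators of bounded risk. Sufficiency is proved with a sequence of
exponentially smoothed, untruncated proper priors. We also show that for
$p\ge3$ no confidence sphere with positive confidence coefficient and bounded
expected volume is admissible, however its center and radius depend on the
data.
\end{abstract}

\section{Introduction}
\label{sec:intro}
We study confidence sets for the mean of $X\sim N_p(\theta,I)$, whose density
is written $\phi(x-\theta)$. A confidence procedure is a Borel function
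$\psi(x,\theta)\in[0,1]$, the probability that $\theta$ is included when $X=x$.
A nonrandomized procedure is the indicator of a family of sets $S(x)$. The
coverage, the volume and the expected volume of $\psi$ are
\[
 \beta_\psi(\theta)=\int\psi(x,\theta)\phi(x-\theta)dx,\qquad
 v_\psi(x)=\int\psi(x,\theta)d\theta,\qquad
 V_\psi(\theta)=E_\theta[v_\psi(X)].
\]
We say that $\tpsi$ dominates $\psi$ if $\beta_{\tpsi}\ge\beta_\psi$ and
$V_{\tpsi}\le V_\psi$ everywhere, and one of these inequalities is strict on a
set of positive Lebesgue measure. A procedure that is not dominated is
admissible. This is the strong admissibility of \citet{Joshi1969}. Procedures
that agree for almost all $(x,\theta)$ are identified, since a null set of
parameter values can be added to every $S(x)$ at no cost in volume.

The usual sphere $\|\theta-x\|\le c_\alpha$ is admissible for $p\le2$
\citep{Joshi1969}. For $p\ge3$ it is inadmissible, as argued by
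\citet{Stein1962} and proved by \citet{Brown1966} and \citet{Joshi1967}.
\citet{HC1982} obtained an explicit improvement by moving the center to a
positive-part James--Stein estimator. Other constructions are due to
\citet{CH1983}, \citet{Shinozaki1989}, \citet{TB1997}, \citet{Samworth2005},
\citet{Efron2006} and \citet{AK2017}; see the survey of \citet{CH2012}.
\citet{LK2017} proved an admissibility theorem for the usual set when $p\le2$
and the variance is unknown.

In point estimation the question of admissibility has a general answer.
\citet{Brown1971} showed that an estimator of $\theta$ with bounded quadratic
risk is admissible exactly when it is generalized Bayes and a diffusion built
from its marginal density $m$ is recurrent. To our knowledge there has been no
counterpart for confidence sets. \citet{Pratt1961} observed that the average
volume under a prior is minimized, for given coverage, by a set of the form
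\begin{equation}\label{eq:NP}
 \{\theta:\ m(x)\le k(\theta)\phi(x-\theta)\},
\end{equation}
and these sets have been developed by \citet{BCH1995}, \citet{YH2018} and
\citet{CC2024}. They are admissible if the prior is proper and the average
volume is finite. This does not tell us which improper priors may be used,
whether admissible procedures of another form exist, or whether the improved
sets listed above can be improved again. The aim of this paper is to supply the
counterpart of Brown's theorem.

Section 2 collects uniform estimates for the sets \eqref{eq:NP} and constructs
the proper priors needed for the method of \citet{Blyth1951}.

Section 3 contains the main theorem. Every admissible procedure with positive
confidence coefficient and bounded expected volume has the form \eqref{eq:NP}.
If $p\ge2$ and the coverage is Lipschitz and bounded away from one, such a set
is admissible if and only if Brown's diffusion is recurrent. The condition does
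not involve the confidence level. The theorems of Brown and Joshi on the usual
sphere are the case of constant $m$.

In Section 4 we determine the admissible procedures whose sets are spheres.
There are none for $p\ge3$. In particular the recentered spheres cited above
are inadmissible. We show that the exact sets of \citet{TB1997} are
inadmissible too.

The shape of the main theorem is that of \citet{Brown1971}, and the necessity
arguments begin with a separation lemma in the manner of \citet{Stein1955}.
The rest is different, because the Bayes risk difference of two confidence
procedures is not a squared distance. It is an integral over a thin layer
around the boundary of \eqref{eq:NP}. In the transient case we use such layers
to move volume from one sample point to another while keeping the coverage
fixed.

The key to sufficiency is an idea of \citet{MT2006}. In a point estimation
problem, they replaced the truncated cutoff functions of \citet{BH1982} by
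exponential averages, which never vanish and whose logarithmic derivatives are
bounded uniformly along the sequence. This property is what the present problem
requires, because the thickness of the boundary layer is the change in the
\emph{logarithm} of the cutoff. Their cutoffs are radial and are built from
regularly varying functions. We apply exponential averaging to the test
functions that define recurrence, and so need no symmetry of the prior.

\section{Preliminaries}
\label{sec:prelim}
We write $|A|$ for Lebesgue measure and $U$ for the unit ball centered at the
origin. The letters $C$ and $c$ denote positive constants that may change from
line to line. They may depend on $p$, the prior and the coverage function, but
not on $x$, $\theta$, $t$ or $i$.

A prior is a nonzero Borel measure $\pi$ for which
$m(x)=\int\phi(x-\theta)\pi(d\theta)$ is finite for all $x$. Put
\[
 \Psi(x)=\log m(x)+\|x\|^2/2,\qquad
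 \delta(x)=\nabla\Psi(x)=x+\nabla\log m(x).
\]
Then $\Psi$ is convex and real analytic, and $\delta=\delta_\pi$ is the
generalized Bayes estimator. We use two conditions on the prior.
\begin{description}
\item[P1] There is $K$ such that $\|\nabla\log m(x)\|\le K$ for all $x$.
\item[P2] $\inf\{\int\|\nabla u\|^2m\,dx:\ u\in C_c^1(R^p),\ \int_Uu^2dx=1\}=0$.
\end{description}
Condition {\bf P2} is the variational form of recurrence of the diffusion
whose generator is the Laplacian plus $\nabla\log m\cdot\nabla$; see
\citet{Brown1971}. Only the variational form enters our proofs.

Let $E[\,\cdot\,|x]$ denote posterior expectation, with $\eta$ as the variable
of integration. We have
\begin{equation}\label{eq:mgf}
 E[e^{z\cdot(\eta-x)}|x]=e^{\|z\|^2/2}\,m(x+z)/m(x).
\end{equation}
Under {\bf P1} the right side lies between $\exp(\|z\|^2/2\pm K\|z\|)$, so that
\begin{equation}\label{eq:expmom}
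 \sup_xE[e^{s\|\eta-x\|}|x]<\infty\qquad\mbox{for every }s>0.
\end{equation}

\subsection{Neyman--Pearson procedures}
Let $\beta:R^p\to(0,1]$ be a Borel function. The ratio $m(x)/\phi(x-\theta)$ is
real analytic and nonconstant in $x$, unless $\pi$ is a point mass at $\theta$;
that single value of $\theta$ can be ignored. Hence, when $\beta(\theta)<1$,
there is a unique $k(\theta)\in(0,\infty)$ for which \eqref{eq:NP} has coverage
$\beta(\theta)$. Put $k(\theta)=\infty$ when $\beta(\theta)=1$. We denote the
resulting set by $S_{\pi,\beta}(x)$ and its indicator by $\psi_{\pi,\beta}$.
Define
\[
 \Lambda(x,\theta)=\log\frac{m(x)}{k(\theta)\phi(x-\theta)},
\]
so that $\theta\in S_{\pi,\beta}(x)$ means $\Lambda(x,\theta)\le0$. When
$k(\theta)<\infty$, the function $\Lambda(\cdot,\theta)$ is convex with gradient
$\delta(x)-\theta$, and
\begin{equation}\label{eq:affine}
 \Lambda(y,\theta)-\Lambda(x,\theta)=\Psi(y)-\Psi(x)-(y-x)\cdot\theta
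 =(y-x)\cdot(\delta(\bar x)-\theta).
\end{equation}
Here $\bar x$ is a point of the segment $[x,y]$ that does not depend on
$\theta$.

Part 2 of the next lemma is a uniform version of the observation of
\citet{CC2024} that $S_{\pi,\beta}(x)$ contains $\delta(x)$.

\begin{lemma}\label{lem:basic}
Assume {\bf P1} and $0<\inf\beta\le\sup\beta<1$.
\begin{enumerate}
\item $c\,m\le k\le Cm$, and
$\big|\Lambda(x,\theta)-\|x-\theta\|^2/2\big|\le K\|x-\theta\|+C$.
\item There are $t_0,r_0\in(0,1)$ such that $\Lambda(x,\theta)\le-t_0$ whenever
$\|x-\bar x\|\le r_0$ and $\|\theta-\delta(\bar x)\|\le r_0$ for some $\bar x$.
\item $P_\theta\{|\Lambda(X,\theta)|\le t\}\le Ct$ for all $t>0$.
\item $\beta$ is Lipschitz if and only if $\log k$ is Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\kappa(\theta)=\log\{m(\theta)/(k(\theta)\phi(0))\}$ we have
\[
 \Lambda(\theta+z,\theta)=\|z\|^2/2+\log\{m(\theta+z)/m(\theta)\}+\kappa(\theta).
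\]
If $Z\sim N_p(0,I)$, then $\beta(\theta)$ lies between the two probabilities
$P\{\|Z\|^2/2\pm K\|Z\|\le-\kappa(\theta)\}$. So $\kappa$ is bounded, and part 1
follows.

We next show that for some $t_*\in(0,1)$,
\begin{equation}\label{eq:depth}
 P_\theta\{\Lambda(X,\theta)\le-t_*\}\ge t_*\qquad\mbox{for all }\theta.
\end{equation}
Otherwise there are $\theta_n$ such that the functions
$\Lambda_n(z)=\Lambda(\theta_n+z,\theta_n)$ satisfy
$P\{\Lambda_n(Z)\le-1/n\}<1/n$. By \eqref{eq:mgf}, $e^{\Lambda_n}$ is the
Laplace transform of a measure, and by part 1 these transforms are locally
uniformly bounded. Along a subsequence they converge pointwise to an everywhere
finite Laplace transform $e^{\Lambda_\infty}$. The function $\Lambda_\infty$ is
real analytic, and it tends to infinity with $\|z\|$ by part 1. Hence
$\Lambda_\infty(Z)$ has no atoms. It follows that $P\{\Lambda_n(Z)\le-1/n\}$ and
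$P\{\Lambda_n(Z)\le0\}=\beta(\theta_n)$ have the same limit, which contradicts
$\inf\beta>0$.

Let $x_\theta$ minimize $\Lambda(\cdot,\theta)$. Then $\delta(x_\theta)=\theta$,
$\|x_\theta-\theta\|\le K$ and $\Lambda(x_\theta,\theta)\le-t_*$. If
$\|\theta-\delta(\bar x)\|\le r_0<1$, then $\|\bar x-x_\theta\|\le2K+1$, and
convexity gives
\[
 \Lambda(\bar x,\theta)\le\Lambda(x_\theta,\theta)
 +(\delta(\bar x)-\theta)\cdot(\bar x-x_\theta)\le-t_*+(2K+1)r_0 .
\]
The gradient of $\Lambda(\cdot,\theta)$ has norm at most $2K+2$ within distance
$r_0$ of $\bar x$. So part 2 holds with $t_0=t_*/2$ and $r_0$ small.

Marginals of log-concave functions are log-concave \citep{Prekopa1973}.
Therefore $F(t)=P_\theta\{\Lambda(X,\theta)\le t\}$ is log-concave in $t$. By
\eqref{eq:depth} and $F\le1$, the slope of $\log F$ on $[-t_*/2,\infty)$ is at
most $2t_*^{-1}\log(1/t_*)$. The same bound holds for the slope of $F$. This
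proves part 3 for $t<t_*/2$, and larger $t$ are trivial.

For part 4 put $s=\|\theta-\eta\|$ and $D=\log k(\eta)-\log k(\theta)$. Then
\begin{equation}\label{eq:shift}
 |\Lambda(\eta+z,\eta)-\Lambda(\theta+z,\theta)+D|\le Ks\qquad\mbox{for all }z.
\end{equation}
If $|D|\le Cs$, part 3 gives $|\beta(\eta)-\beta(\theta)|\le Cs$. For the
converse, consider the lines in a fixed direction through the ball of radius
$r_0$ around $x_\theta$. Along each of them $\Lambda(\cdot,\theta)$ rises from a
negative value to a value above $1$. It does so within a bounded distance of
$\theta$ and with bounded slope. Hence
$P_\theta\{0<\Lambda(X,\theta)\le t\}\ge ct$ for $0<t\le1$. If $D>Ks$, this and
\eqref{eq:shift} give $\beta(\eta)-\beta(\theta)\ge c\min(1,D-Ks)$. When $\beta$
is Lipschitz we obtain $D\le Cs$ for all small $s$, as required.
\end{proof}

The following lemma says that, for two nearby sample points, there are many
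parameter values that barely accept one and barely reject the other. This is
where $p\ge2$ is needed. Let
\begin{align*}
 \cA&=\{(x,y):\ r_0/2\le\|x-y\|\le r_0\},\\
 \Theta_t(x,y)&=\{\theta:\ -2t<\Lambda(x,\theta)\le-t,\ \
 t<\Lambda(y,\theta)\le2t\}.
\end{align*}

\begin{lemma}\label{lem:cross}
Assume $p\ge2$, {\bf P1}, $0<\inf\beta\le\sup\beta<1$, and that $\beta$ is
Lipschitz. Let $t_1=\min(t_0/2,r_0^2/13)$. Then $|\Theta_t(x,y)|\ge ct^2$ for all
$(x,y)\in\cA$ and $0<t\le t_1$.
\end{lemma}

\begin{proof}
Let $s=\|y-x\|$ and $e_1=(y-x)/s$, and take a unit vector $e_2$ orthogonal to
$e_1$. With $\bar x$ as in \eqref{eq:affine}, consider
\[
 \theta=\delta(\bar x)-ae_1+be_2+\zeta,\qquad
 \frac{11t}{4s}\le a\le\frac{13t}{4s},\quad
 \zeta\perp e_1,e_2,\quad\|\zeta\|\le\frac{r_0}{2}.
\]
The component $\zeta$ is absent when $p=2$. Since $a\le r_0/2$, part 2 of Lemma
\ref{lem:basic} gives $\Lambda(x,\theta)\le-t_0\le-2t$ at $b=0$. By part 1,
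$\Lambda(x,\theta)>0$ at $b=R$, for a constant $R$. By part 4,
$\Lambda(x,\theta)$ is Lipschitz in $b\in[0,R]$ with a uniform constant. So it
lies in $(-7t/4,-5t/4)$ on a set of $b$ of length at least $ct$. For these $b$,
\eqref{eq:affine} gives
$\Lambda(y,\theta)=\Lambda(x,\theta)+as\in(t,2t)$. Integration over $a$ and
$\zeta$ completes the proof.
\end{proof}

\subsection{A smooth sequence of proper priors}
Assume {\bf P1} and {\bf P2}. Take a minimizing sequence in {\bf P2}, rescaled
so that $\int_Uu_i^2=|U|$. By the Poincar\'e inequality on balls, $|u_i|\to1$ in
$L^2$ on every ball. Replace $u_i$ by $\min(|u_i|,1)$ and pass to a subsequence.
We obtain nonzero Lipschitz functions of compact support with
\[
 0\le u_i\le1,\qquad u_i\to1\ \mbox{ a.e.},\qquad
 \int\|\nabla u_i\|^2m\,dx\to0 .
\]
Let $N=K+1$, and let $w$ be the probability density proportional to
$e^{-N\|z\|}$. Define
\[
 h_i=u_i*w,\qquad G_i=\|\nabla u_i\|*w,\qquad H_i(x)=E[h_i^2(\eta)|x].
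\]
The prior $h_i^2\pi$ has marginal density $mH_i$. The quantity that will
displace the boundary of the confidence set is
\[
 \Delta_i(x,\theta)=\log H_i(x)-\log h_i^2(\theta).
\]

\begin{thm}\label{thm:h}
\begin{enumerate}
\item $0<h_i\le1$, and $h_i\to1$ and $H_i\to1$ pointwise.
\item $|\Delta_i(x,\theta)|\le C+2N\|x-\theta\|$.
\item For every $R$ there is $C_R$, independent of $i$, such that
$|\Delta_i(x,\theta)|\le C_RG_i(\theta)/h_i(\theta)$ whenever
$\|x-\theta\|\le R$.
\item $\int h_i^2m\,dx$ and $\int h_i^2d\pi$ are finite, and
$\int G_i^2m\,dx\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
Part 1 follows from dominated convergence. Since $w(x+z)\le e^{N\|z\|}w(x)$,
both $\log h_i$ and $\log G_i$ are Lipschitz with constant $N$. Also
$\|\nabla h_i\|\le G_i$. Thus $l(\eta)=\log\{h_i^2(\eta)/h_i^2(\theta)\}$
satisfies
\[
 |l(\eta)|\le2\|\eta-\theta\|\min\big\{N,\
 e^{2N\|\eta-\theta\|}G_i(\theta)/h_i(\theta)\big\}.
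\]
We have $\Delta_i=\log E[e^l|x]$, so by Jensen's inequality
\[
 |\Delta_i(x,\theta)|\le\log E[e^{|l|}|x]\le E[\,|l|e^{|l|}\,|x].
\]
Parts 2 and 3 follow from \eqref{eq:expmom} and
$\|\eta-\theta\|\le\|\eta-x\|+\|x-\theta\|$.

By {\bf P1} and $N>K$ we have $w*m\le Cm$. Hence, for every $f\ge0$,
\[
 \int(f*w)^2m\le\int(f^2*w)\,m=\int f^2\,(w*m)\le C\int f^2m .
\]
Apply this to $u_i$ and to $\|\nabla u_i\|$. Finally $H_i\le Ch_i^2$ by part 2,
so $\int h_i^2d\pi=\int H_im\,dx<\infty$.
\end{proof}

\section{Admissibility}
\label{sec:adm}
The conditions on a procedure $\psi$ are as follows.
\begin{description}
\item[C1] $\inf\beta_\psi>0$ and $\sup V_\psi<\infty$.
\item[C2] $\sup\beta_\psi<1$.
\item[C3] $\beta_\psi$ is Lipschitz.
\end{description}
Condition {\bf C1} plays the role of bounded risk in Brown's theorem. It holds
for every procedure that is at least as good as the usual sphere. Conditions
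{\bf C2} and {\bf C3} hold for every exact procedure, that is, whenever
$\beta_\psi\equiv1-\alpha$ with $0<\alpha<1$.

Given $\psi$, let $\cK$ be the set of procedures $\tpsi$ with
$\beta_{\tpsi}\ge\beta_\psi$ almost everywhere. For a locally integrable $b\ge0$
with $\int bv_\psi<\infty$, the largest possible saving in $b$-weighted volume
is
\[
 \cR(b)=\sup_{\tpsi\in\cK}\int b(x)\{v_\psi(x)-v_{\tpsi}(x)\}dx .
\]
Two lemmas are needed for the main theorem.

\begin{lemma}\label{lem:sep}
Let $\cB$ be a convex cone of such functions $b$, and let $\epsilon>0$. If
$\cR(b)\ge\epsilon\int_Ub$ for all $b\in\cB$, then there is $\tpsi\in\cK$ with
\[
 \int bv_{\tpsi}\le\int bv_\psi-\epsilon\int_Ub\qquad\mbox{for all }b\in\cB.
\]
\end{lemma}

\begin{proof}
The set $\cK$ is convex and weak$^*$ compact in $L^\infty(R^{2p})$. The
functional $J_b(\tpsi)=\int b(v_{\tpsi}-v_\psi+\epsilon1_U)$ takes values in
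$(-\infty,\infty]$, is affine and bounded below, and is lower semicontinuous. By
compactness it is enough to treat finitely many $b_1,\dots,b_n$. Let $Y$ be the
set of $y\in R^n$ for which some $\tpsi\in\cK$ satisfies $J_{b_j}(\tpsi)\le y_j$
for all $j$. It is nonempty, closed, convex and bounded below in each
coordinate.

If $0\notin Y$, then $\inf_{y\in Y}\lambda\cdot y>0$ for some vector
$\lambda\ge0$. Since $Y$ is bounded below, we may take every $\lambda_j$
positive. Then $b=\sum\lambda_jb_j$ satisfies $\inf_{\cK}J_b>0$. This says
$\cR(b)<\epsilon\int_Ub$, contrary to the hypothesis.
\end{proof}

\begin{lemma}\label{lem:drift}
Let $\gamma=\nabla\log m$. If $\sup_\theta E_\theta\|\gamma(X)\|<\infty$, then
{\bf P1} holds. In particular {\bf P1} holds if $\delta_\pi$ has bounded
quadratic risk. It also holds if $\psi_{\pi,\beta}$ satisfies {\bf C1}.
\end{lemma}

\begin{proof}
Convexity of $\Psi$ gives $\gamma(x+z)\cdot z\ge\gamma(x)\cdot z-\|z\|^2$. If
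$\gamma(x)\ne0$ and $z$ is within $1/2$ of $\gamma(x)/\|\gamma(x)\|$, it follows
that $\|\gamma(x+z)\|\ge\|\gamma(x)\|/3-3/2$. Hence
$\|\gamma(x)\|\le C+CE_x\|\gamma(X)\|$, which proves the first two assertions.

Suppose that $\psi=\psi_{\pi,\beta}$ satisfies {\bf C1}. Choose $z_0>0$ with
$P\{N(0,1)>z_0\}<\inf\beta$. Let $\|\gamma(x)\|>4z_0$, and let $\theta$ be within
$\|\gamma(x)\|/4$ of $x+\gamma(x)/2$. Then
\[
 (\delta(x)-\theta)\cdot(\theta-x)\ge\tfrac3{16}\|\gamma(x)\|^2,\qquad
 \|\delta(x)-\theta\|\le\tfrac34\|\gamma(x)\|.
\]
So $\theta$ lies at depth more than $z_0$ in the half-space
$\cH=\{y:(\delta(x)-\theta)\cdot(y-x)\ge0\}$. Hence
$P_\theta(X\in\cH)>1-\beta(\theta)$, and some $y\in\cH$ has
$\Lambda(y,\theta)\le0$. By convexity
$\Lambda(x,\theta)\le\Lambda(y,\theta)$, so $\theta\in S_{\pi,\beta}(x)$. We have
shown that $\|\gamma(x)\|\le4z_0+Cv_\psi(x)^{1/p}$ for all $x$. The first
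assertion now applies.
\end{proof}

Our main result is the following.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item If $\psi$ satisfies {\bf C1} and is admissible, then
$\psi=\psi_{\pi,\beta}$ almost everywhere, where $\beta=\beta_\psi$ and $\pi$ is
a prior satisfying {\bf P1}.
\item Assume {\bf P1}, {\bf P2} and $0<\inf\beta\le\sup\beta<1$. Then
$\psi_{\pi,\beta}$ has bounded volume and is admissible.
\item Assume $p\ge2$, {\bf P1}, $0<\inf\beta\le\sup\beta<1$, and that $\beta$ is
Lipschitz. If {\bf P2} fails, then $\psi=\psi_{\pi,\beta}$ is inadmissible. In
fact there are $\tpsi$ and $\epsilon>0$ with $\beta_{\tpsi}\ge\beta$ and
$v_{\tpsi}\le v_\psi-\epsilon1_U$ almost everywhere.
\end{enumerate}
Consequently, for $p\ge2$, a procedure satisfying {\bf C1}--{\bf C3} is
admissible if and only if it equals $\psi_{\pi,\beta}$ almost everywhere for a
prior satisfying {\bf P1} and {\bf P2}.
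\end{thm}

Parts 1 and 2 hold for every $p\ge1$ and require no continuity of the coverage.
We do not prove part 3 for $p=1$ or for coverage functions that are not
Lipschitz.

We give two corollaries before the proof. They use the following results of
\citet{Brown1971}. An estimator with bounded quadratic risk is admissible if and
only if it equals $\delta_\pi$ almost everywhere for a prior satisfying
{\bf P2}. If $m(x)=m_0(\|x\|)$, then {\bf P2} is equivalent to
$\int_1^\infty r^{1-p}m_0(r)^{-1}dr=\infty$.

\begin{corollary}\label{cor:bij}
Let $p\ge2$ and $0<\alpha<1$. The map $\delta_\pi\mapsto S_{\pi,1-\alpha}$ is a
bijection from the admissible estimators with bounded quadratic risk onto the
admissible confidence procedures with coverage $1-\alpha$ and bounded expected
volume.
\end{corollary}

\begin{proof}
The estimator $\delta_\pi$ determines $m$ up to a constant factor, so the map is
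well defined. By Lemma \ref{lem:drift}, $\delta_\pi$ has bounded risk if and only
if {\bf P1} holds. By Brown's theorem and Theorem \ref{thm:main}, both classes
are therefore indexed by the priors satisfying {\bf P1} and {\bf P2}.

It remains to prove injectivity. Let two such priors give the same procedure,
and put $D=\log(m_2/m_1)$. Define $\cA$ and $\Theta_t$ from the first prior. For
almost every $(x,y)\in\cA$ and almost every $\theta\in\Theta_t(x,y)$,
\[
 \Lambda_1(y,\theta)-\Lambda_1(x,\theta)\le4t,\qquad
 \Lambda_2(y,\theta)-\Lambda_2(x,\theta)>0 .
\]
Such $\theta$ exist by Lemma \ref{lem:cross}, so $D(y)-D(x)>-4t$. Let $t\to0$ and
interchange $x$ and $y$. By continuity $D(x)=D(y)$ on $\cA$, and $D$ is constant.
\end{proof}

\begin{corollary}\label{cor:test}
Let $p\ge2$. Let $\pi$ have a locally integrable density $g(\|\theta\|)$, where
$\log g$ is Lipschitz on $[1,\infty)$. For every $0<\alpha<1$, the procedure
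$S_{\pi,1-\alpha}$ is admissible if and only if
\[
 \int_1^\infty\frac{dr}{r^{p-1}g(r)}=\infty .
\]
\end{corollary}

\begin{proof}
For $\|x\|,\|\theta\|\ge1$ the ratio $g(\|\theta\|)/g(\|x\|)$ lies between
$e^{\pm C\|\theta-x\|}$. As $\|x\|\to\infty$, the contribution of $\theta\in U$ to
$m(x)$ and to $\nabla m(x)$ is $o(g(\|x\|))$. Hence, for large $\|x\|$,
$m(x)\ge c\,g(\|x\|)$ and $m(x)+\|\nabla m(x)\|\le Cg(\|x\|)$. So {\bf P1} holds,
and {\bf P2} is equivalent to divergence of the integral.
\end{proof}

The choice $g=1$ gives the usual sphere and the known boundary between $p=2$ and
$p=3$. For $g(r)=r^{2-p}\log^a(r+2)$, a scale of priors discussed by
\citet{MT2006} in point estimation, the confidence procedure is admissible
exactly when $a\le1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part 1.} Let $\cB$ consist of the finite nonnegative combinations of the
densities $\phi(\cdot-\theta)$. If the hypothesis of Lemma \ref{lem:sep} held for
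some $\epsilon$, we would obtain $\tpsi\in\cK$ with
$V_{\tpsi}(\theta)\le V_\psi(\theta)-\epsilon P_\theta(X\in U)$ for all $\theta$.
As $\psi$ is admissible, there are marginal densities $m_n\in\cB$ with
\begin{equation}\label{eq:mn}
 \int_Um_n=1,\qquad\cR(m_n)\to0 .
\end{equation}

We first show that $m_n(x_0)$ is bounded for each $x_0$. Suppose that it tends to
infinity along a subsequence. The convex function $\log m_n(x)+\|x\|^2/2$ is at
least its value at $x_0$ on a half-space whose boundary passes through $x_0$.
Along a further subsequence the unit normals converge. Then $m_n\to\infty$
uniformly on compact subsets of an open half-space $\cH$.

The set of $\theta$ with $P_\theta(X\in\cH)>1-\inf\beta/2$ has infinite measure.
The set of $\theta$ with $\int_U\psi(x,\theta)dx>|U|/2$ has finite measure,
because $\int_Uv_\psi<\infty$. Choose a bounded set $T$ of positive measure that
lies in the first set and misses the second. Then $\iint_{\cH\times T}\psi>0$, so
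$\iint_{F\times T}\psi>0$ for some compact $F\subset\cH$. For small $\epsilon>0$,
\[
 \tpsi=\psi+(1-\psi)1_{U\times T}-\epsilon\psi1_{F\times T}
\]
belongs to $\cK$, since $\phi(x-\theta)$ is bounded below on $U\times T$. Thus
\[
 \cR(m_n)\ge\epsilon\iint_{F\times T}m_n(x)\psi(x,\theta)\,dx\,d\theta-|T|\to\infty,
\]
which contradicts \eqref{eq:mn}.

The functions $m_n/\phi$ are therefore Laplace transforms of measures, bounded at
each point of $R^p$. A subsequence converges locally uniformly to the Laplace
transform of a measure. Hence $m_n\to m$ locally uniformly, where $m$ is the
marginal density of some $\pi$. We have $\pi\ne0$ because $\int_Um=1$.

Put $f=\psi_{\pi,\beta}-\psi$, and suppose that $f$ is not zero almost
everywhere. For almost every $\theta$ we have
$\int f(x,\theta)\phi(x-\theta)dx=0$, and $f(\cdot,\theta)=0$ almost everywhere if
$\beta(\theta)=1$. Let $f_\pm^R$ be the positive and negative parts of $f$,
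restricted to $\|x\|,\|\theta\|\le R$. Put
$a_\pm(\theta)=\int f_\pm^R(x,\theta)\phi(x-\theta)dx$ and $a=\min(a_+,a_-)$. For
large $R$, the set $\{a>0\}$ has positive measure. Define
\[
 \tpsi=\psi+(a/a_+)f_+^R-(a/a_-)f_-^R
\]
on this set of $\theta$, and $\tpsi=\psi$ elsewhere. This procedure has the same
coverage as $\psi$. Since $f_+^R$ is supported where $\Lambda\le0$ and $f_-^R$
where $\Lambda>0$,
\[
 \iint m\,(\psi-\tpsi)=\int_{\{a>0\}}\int
 \{m(x)-k(\theta)\phi(x-\theta)\}(\psi-\tpsi)\,dx\,d\theta>0 .
\]
The function $\psi-\tpsi$ has bounded support, so $\liminf\cR(m_n)>0$. This again
contradicts \eqref{eq:mn}. Hence $\psi=\psi_{\pi,\beta}$ almost everywhere, and
{\bf P1} follows from Lemma \ref{lem:drift}.

\medskip
\emph{Part 2.} Write $\psi=\psi_{\pi,\beta}$. Its volume is bounded by part 1 of
Lemma \ref{lem:basic}. Suppose that $\beta_{\tpsi}\ge\beta$ and
$V_{\tpsi}\le V_\psi$. Integrate the second inequality against $h_i^2d\pi$ and the
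first against $kh_i^2d\theta$. All the integrals are finite by part 4 of Theorem
\ref{thm:h} and $k\le Cm$. We obtain
\begin{equation}\label{eq:blyth}
 \iint(\tpsi-\psi)Q_i\,dx\,d\theta\le0,
\end{equation}
where
\[
 Q_i=m(x)H_i(x)-k(\theta)h_i^2(\theta)\phi(x-\theta)
 =k(\theta)h_i^2(\theta)\phi(x-\theta)\{e^{\Lambda+\Delta_i}-1\}.
\]

We have $\tpsi-\psi\le0$ where $\Lambda\le0$, and $\tpsi-\psi\ge0$ where
$\Lambda>0$. So the integrand in \eqref{eq:blyth} can be negative only where
$\Lambda\le0<\Lambda+\Delta_i$ or $\Lambda+\Delta_i<0<\Lambda$. On this set
$|\Lambda|\le|\Delta_i|$ and $|\Lambda+\Delta_i|\le|\Delta_i|$. Now $\Lambda$ grows
quadratically in $\|x-\theta\|$, whereas $|\Delta_i|$ grows at most linearly by
part 2 of Theorem \ref{thm:h}. Hence $\|x-\theta\|\le R$ and $|\Delta_i|\le C$ on
this set, with constants that do not depend on $i$. Part 3 of Theorem
\ref{thm:h} then gives, on the same set,
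\[
 |\Lambda|\le C\frac{G_i(\theta)}{h_i(\theta)},\qquad
 |e^{\Lambda+\Delta_i}-1|\le C\frac{G_i(\theta)}{h_i(\theta)} .
\]
By parts 1 and 3 of Lemma \ref{lem:basic}, the integral of the negative part of
$(\tpsi-\psi)Q_i$ is at most
\[
 C\int k\,h_i^2\,\frac{G_i}{h_i}\,
 P_\theta\Big\{|\Lambda(X,\theta)|\le C\frac{G_i(\theta)}{h_i(\theta)}\Big\}d\theta
 \le C\int G_i^2\,m\,d\theta,
\]
which tends to zero. By \eqref{eq:blyth}, the integral of the positive part tends
to zero as well. Since $Q_i\to m-k\phi$ pointwise, Fatou's lemma gives
\[
 \iint|\tpsi-\psi|\,|m(x)-k(\theta)\phi(x-\theta)|\,dx\,d\theta=0 .
\]
The second factor is positive almost everywhere. So $\tpsi=\psi$ almost
everywhere, and $\psi$ is admissible.

\medskip
\emph{Part 3.} Write $\psi=\psi_{\pi,\beta}$. Let $\cB$ be the cone of bounded
nonnegative Borel functions of compact support. By Lemma \ref{lem:sep} it is
enough to prove that $\cR(b)\ge c\int_Ub$ on $\cB$, with $c$ independent of $b$.
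Write $b=mu^2$ with $u\ge0$.

Let $\mathcal T=\{2^{-j}t_1:j=0,1,\dots\}$. Put $W(x,y,\theta)=\epsilon/t$ if there
is $t\in\mathcal T$ with
\[
 (x,y)\in\cA,\qquad\theta\in\Theta_t(x,y),\qquad u(x)>e^{4t}u(y),
\]
and put $W=0$ otherwise. The intervals $(t,2t]$, $t\in\mathcal T$, are disjoint.
So this $t$ is determined by $\Lambda(x,\theta)$ alone, and also by
$\Lambda(y,\theta)$ alone. On the support of $W$, the distances $\|x-\theta\|$ and
$\|y-\theta\|$ are bounded by a constant. By parts 1 and 3 of Lemma
\ref{lem:basic}, $|\{y:|\Lambda(y,\theta)|\le2t\}|\le Ct$ for $t\le t_1$. Hence
\[
 \int W(x,y,\theta)dy\le C\epsilon\,\phi(x-\theta),\qquad
 \int W(y,x,\theta)dy\le C\epsilon\,\phi(x-\theta).
\]
The first integral vanishes unless $\psi(x,\theta)=1$, and the second vanishes
unless $\psi(x,\theta)=0$. Fix $\epsilon$, independently of $u$, so that
$C\epsilon\le1$. Then
\[
 \tpsi(x,\theta)=\psi(x,\theta)+\frac1{\phi(x-\theta)}
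 \int\{W(y,x,\theta)-W(x,y,\theta)\}dy
\]
is a procedure. By Fubini's theorem it has the same coverage as $\psi$.

Since $b(x)/\phi(x-\theta)=k(\theta)e^{\Lambda(x,\theta)}u^2(x)$, its saving in
volume is
\[
 \int b\,(v_\psi-v_{\tpsi})=\iiint W(x,y,\theta)k(\theta)
 \{e^{\Lambda(x,\theta)}u^2(x)-e^{\Lambda(y,\theta)}u^2(y)\}\,dx\,dy\,d\theta .
\]
Where $W=\epsilon/t$, the expression in braces is at least
$(e^{-2t}-e^{-6t})u^2(x)\ge ct\,u^2(x)$, and $k(\theta)\ge c\,m(x)$. Lemma
\ref{lem:cross} now gives
\[
 \cR(b)\ge c\iint_{\cA}m(x)u^2(x)
 \sum_{t\in\mathcal T:\ u(x)>e^{4t}u(y)}t^2\ dx\,dy .
\]
If $u(x)>u(y)$, the largest $t$ in the sum is at least
$\min[t_1,\frac18\log\{u(x)/u(y)\}]$, and hence at least $c\{1-u(y)/u(x)\}$. The
set $\cA$ is symmetric, and $m(x)/m(y)$ is bounded on it. Therefore
\begin{equation}\label{eq:nonlocal}
 \cR(b)\ge c\iint_{\cA}m(x)\{u(x)-u(y)\}^2dx\,dy .
\end{equation}

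Let $\omega$ be a smooth probability density supported in
$r_0/2\le\|z\|\le r_0$, and put $\bar u=u*\omega$. Since $\int\omega=1$ and
$\int\nabla\omega=0$, the Cauchy--Schwarz inequality gives
\[
 \{\bar u(x)-u(x)\}^2+\|\nabla\bar u(x)\|^2
 \le C\int_{\{y:(x,y)\in\cA\}}\{u(x)-u(y)\}^2dy .
\]
Because {\bf P2} fails, $\int_U\bar u^2\le C\int\|\nabla\bar u\|^2m$. Combining
these two bounds with \eqref{eq:nonlocal}, we find
\[
 \int_Ub\le C\int_U\bar u^2+C\int_U(u-\bar u)^2m\le C\,\cR(b).
\]
This completes the proof.
\end{proof}

\section{Confidence spheres and their inadmissibility}
\label{sec:spheres}
Most of the improved procedures in the literature report a sphere
\begin{equation}\label{eq:ball}
 S(x)=\{\theta:\ \|\theta-d(x)\|\le\rho(x)\},
\end{equation}
whose center is a shrinkage estimator. One might expect an admissible center and
a well chosen radius to give an admissible procedure. The next theorem shows that
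this never happens in the dimensions where shrinkage is useful. The functions $d$
and $\rho$ are only assumed to be Borel.

\begin{thm}\label{thm:sphere}
Let $p\ge2$, and suppose that \eqref{eq:ball} satisfies {\bf C1}. It is admissible
if and only if $p=2$, $d(x)=x$ almost everywhere, and $\exp\{-\rho^2(x)/2\}$ equals
the marginal density of a prior almost everywhere. In particular it is
inadmissible for every $p\ge3$.
\end{thm}

\begin{proof}
Suppose that \eqref{eq:ball} is admissible. By part 1 of Theorem \ref{thm:main},
there are a prior satisfying {\bf P1} and a set $\Omega$ with null complement such
that $S(x)=S_{\pi,\beta}(x)$ up to a null set for every $x\in\Omega$. The set
$S_{\pi,\beta}(x)$ contains $S_{\pi,\beta_0}(x)$ for the constant
$\beta_0=\inf\beta/2$. Apply part 2 of Lemma \ref{lem:basic} to $\beta_0$. It shows
that, for $x\in\Omega$, the point $\delta(\bar x)$ is interior to $S(x)$ whenever
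$\|x-\bar x\|\le r_0$.

Take distinct $x,y\in\Omega$ with $\|x-y\|\le r_0$, and let
$l(\theta)=\Psi(y)-\Psi(x)-(y-x)\cdot\theta$. By \eqref{eq:affine}, $l\ge0$ on the
closure of $S(x)\setminus S(y)$, and $l\le0$ on the closure of
$S(y)\setminus S(x)$. Moreover $l$ vanishes at a point interior to both balls.

If $S(y)$ were a proper subset of $S(x)$, the first closure would contain the whole
boundary of $S(x)$. Then $l\ge0$ on $S(x)$, which is impossible for a nonconstant
affine function with an interior zero. The reverse inclusion is excluded in the
same way. So either the balls coincide, or their boundaries meet in a
$(p-2)$-dimensional sphere of positive radius. In the second case this sphere lies
in both closures, and $l$ vanishes on the hyperplane that it spans. In either case
there is a number $\lambda(x,y)$ such that, for all $\theta$,
\[
 \|\theta-d(y)\|^2-\rho^2(y)-\|\theta-d(x)\|^2+\rho^2(x)=2\lambda(x,y)\,l(\theta).
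\]
Comparison of coefficients gives
\begin{align*}
 d(y)-d(x)&=\lambda(x,y)(y-x),\\
 \|d(y)\|^2-\rho^2(y)-\|d(x)\|^2+\rho^2(x)&=2\lambda(x,y)\{\Psi(y)-\Psi(x)\}.
\end{align*}

Sum the first relation around a nondegenerate triangle with vertices in $\Omega$ and
diameter at most $r_0$. The three values of $\lambda$ must be equal. So $\lambda$ is
constant on each ball of diameter $r_0$. By connectedness of $R^p$ it is a single
constant, and on $\Omega$
\[
 d(x)=\lambda x+\mu,\qquad\|d(x)\|^2-\rho^2(x)=2\lambda\Psi(x)+\mbox{const}.
\]
Since $\delta(x)\in S(x)$, we have $\|d(x)-x\|\le K+\rho(x)$. By {\bf C1},
$E_\theta\|d(X)-X\|$ is bounded, and this forces $\lambda=1$. Thus
\begin{equation}\label{eq:rho}
 \rho^2(x)=2\mu\cdot x-2\log m(x)+\mbox{const}\qquad\mbox{on }\Omega.
\end{equation}
The right side is Lipschitz, so {\bf C1} implies that it is bounded. Hence
$c\,e^{\mu\cdot x}\le m(x)\le Ce^{\mu\cdot x}$, and {\bf C2} holds.

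By \eqref{eq:rho}, for $x\in\Omega$ the set $S(x)$ is \eqref{eq:NP} with
$k(\theta)$ proportional to $e^{\mu\cdot\theta}$. Part 4 of Lemma \ref{lem:basic}
gives {\bf C3}, so {\bf P2} holds by part 3 of Theorem \ref{thm:main}. If
$\mu\ne0$, integration by parts gives
\[
 \int u^2e^{\mu\cdot x}dx\le4\|\mu\|^{-2}\int\|\nabla u\|^2e^{\mu\cdot x}dx
 \qquad\mbox{for all }u\in C_c^1(R^p),
\]
which contradicts {\bf P2}. If $\mu=0$ and $p\ge3$, Hardy's inequality contradicts
{\bf P2}. So $\mu=0$ and $p=2$, and \eqref{eq:rho} gives the stated form of $\rho$.

Conversely, let $p=2$, $d(x)=x$ and $m=e^{-\rho^2/2}$. Then \eqref{eq:ball} is
\eqref{eq:NP} with constant $k$, and Lemma \ref{lem:drift} gives {\bf P1}. As above,
$\rho$ is bounded and {\bf C2} holds. Since $m\le1$ and $p=2$, {\bf P2} holds. Part 2
of Theorem \ref{thm:main} applies.
\end{proof}

Theorem \ref{thm:sphere} applies to the spheres of \citet{HC1982}, \citet{CH1983},
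\citet{Samworth2005} and \citet{AK2017} whenever their confidence coefficient is
positive. In the following two examples the coverage can even be raised without
changing the volume at any sample point. The tool is Lemma \ref{lem:swap}, which is
proved at the end of the section.

\begin{example}\label{ex:HC}
Let $p\ge2$ and $d(x)=f(\|x\|)x$. Suppose that for large arguments $f$ is continuous
and strictly monotone and $\rho$ is continuous. Suppose also that $d(x)-x\to0$ and
$\rho(x)\to c_\alpha$ as $\|x\|\to\infty$. This covers the spheres of \citet{HC1982}
and \citet{CH1983}.

Take linearly independent $x$ and $y$ far from the origin, with $\|x-y\|=c_\alpha$
and $\|x\|\ne\|y\|$. The boundaries of $S(x)$ and $S(y)$ cross, and $d(x)-d(y)$ is not
parallel to $x-y$. So $(x-y)\cdot\theta$ is not constant on their intersection. Near
two points of the intersection we can choose
$\theta\in\mbox{int}\,S(x)\setminus S(y)$ and
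$\eta\in\mbox{int}\,S(y)\setminus S(x)$ with $(x-y)\cdot(\theta-\eta)<0$. Lemma
\ref{lem:swap} applies.
\end{example}

\begin{example}
The exact procedure of \citet{TB1997} accepts $\theta$ when $x$ lies in a ball with
center $\{1+(A+B\|\theta\|^2)^{-1}\}\theta$, where $A\ge0$ and $B>0$. The radius is
continuous for $\theta\ne0$ and tends to $c_\alpha$ as $\|\theta\|\to\infty$. The
hypothesis of Lemma \ref{lem:swap} is symmetric in the sample point and the parameter.
So the argument of Example \ref{ex:HC}, with these roles exchanged, shows that the
procedure is inadmissible for $p\ge2$. By contrast, Tseng and Brown showed that each
of the underlying tests is admissible.
\end{example}

The last lemma adapts the two-point exchange that is used to prove monotonicity of
optimal transport plans; see \citet{Villani2003}.

\begin{lemma}\label{lem:swap}
Suppose that $\psi=1$ near $(x,\theta)$ and $(y,\eta)$, that $\psi=0$ near $(x,\eta)$
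and $(y,\theta)$, and that $(x-y)\cdot(\theta-\eta)<0$. Then $\psi$ is dominated by a
procedure $\tpsi$ with $v_{\tpsi}=v_\psi$ everywhere.
\end{lemma}

\begin{proof}
By the last hypothesis there is $\lambda$ with
\[
 \frac{\phi(x-\theta)}{\phi(y-\theta)}<\lambda<\frac{\phi(x-\eta)}{\phi(y-\eta)} .
\]
Let $B_x,B_y,B_\theta,B_\eta$ be balls of the same small radius around the four
points. For small $\epsilon>0$,
\[
 \tpsi=\psi+\epsilon\big(1_{B_x\times B_\eta}-1_{B_x\times B_\theta}\big)
 +\epsilon\lambda\big(1_{B_y\times B_\theta}-1_{B_y\times B_\eta}\big)
\]
takes values in $[0,1]$ and has the same volume as $\psi$. By the choice of $\lambda$
and the continuity of $\phi$, its coverage is strictly larger on
$B_\theta\cup B_\eta$. It is unchanged elsewhere.
\end{proof}

\begin{thebibliography}{99}
\bibitem[Abeysekera and Kabaila(2017)]{AK2017}
Abeysekera, W. and Kabaila, P. (2017). Optimized recentered confidence spheres for the
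multivariate normal mean. \emph{Electron. J. Stat.} {\bf 11} 1798--1826.

\bibitem[Blyth(1951)]{Blyth1951}
Blyth, C. R. (1951). On minimax statistical decision procedures and their
admissibility. \emph{Ann. Math. Statist.} {\bf 22} 22--42.

\bibitem[Brown(1966)]{Brown1966}
Brown, L. D. (1966). On the admissibility of invariant estimators of one or more
location parameters. \emph{Ann. Math. Statist.} {\bf 37} 1087--1136.

\bibitem[Brown(1971)]{Brown1971}
Brown, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble
boundary value problems. \emph{Ann. Math. Statist.} {\bf 42} 855--903.

\bibitem[Brown et al.(1995)]{BCH1995}
Brown, L. D., Casella, G. and Hwang, J. T. G. (1995). Optimal confidence sets,
bioequivalence, and the lima\c{c}on of Pascal. \emph{J. Amer. Statist. Assoc.}
{\bf 90} 880--889.

\bibitem[Brown and Hwang(1982)]{BH1982}
Brown, L. D. and Hwang, J. T. (1982). A unified admissibility proof. In
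\emph{Statistical Decision Theory and Related Topics III} {\bf 1} 205--230. Academic
Press, New York.

\bibitem[Casella and Hwang(1983)]{CH1983}
Casella, G. and Hwang, J. T. (1983). Empirical Bayes confidence sets for the mean of a
multivariate normal distribution. \emph{J. Amer. Statist. Assoc.} {\bf 78} 688--698.

\bibitem[Casella and Hwang(2012)]{CH2012}
Casella, G. and Hwang, J. T. G. (2012). Shrinkage confidence procedures.
\emph{Statist. Sci.} {\bf 27} 51--60.

\bibitem[Cortinovis and Caron(2024)]{CC2024}
Cortinovis, S. and Caron, F. (2024). Bayes-assisted confidence regions: focal point
estimator and bounded-influence priors. arXiv:2410.20169.

\bibitem[Efron(2006)]{Efron2006}
Efron, B. (2006). Minimum volume confidence regions for a multivariate normal mean
vector. \emph{J. R. Stat. Soc. Ser. B} {\bf 68} 655--670.

\bibitem[Hwang and Casella(1982)]{HC1982}
Hwang, J. T. and Casella, G. (1982). Minimax confidence sets for the mean of a
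multivariate normal distribution. \emph{Ann. Statist.} {\bf 10} 868--881.

\bibitem[Joshi(1967)]{Joshi1967}
Joshi, V. M. (1967). Inadmissibility of the usual confidence sets for the mean of a
multivariate normal population. \emph{Ann. Math. Statist.} {\bf 38} 1868--1875.

\bibitem[Joshi(1969)]{Joshi1969}
Joshi, V. M. (1969). Admissibility of the usual confidence sets for the mean of a
univariate or bivariate normal population. \emph{Ann. Math. Statist.} {\bf 40}
1042--1067.

\bibitem[Leeb and Kabaila(2017)]{LK2017}
Leeb, H. and Kabaila, P. (2017). Admissibility of the usual confidence set for the
mean of a univariate or bivariate normal population: the unknown variance case.
\emph{J. R. Stat. Soc. Ser. B} {\bf 79} 801--813.

\bibitem[Maruyama and Takemura(2006)]{MT2006}
Maruyama, Y. and Takemura, A. (2006). Admissibility and minimaxity of generalized
Bayes estimators for spherically symmetric family. arXiv:math/0604417.

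\bibitem[Pratt(1961)]{Pratt1961}
Pratt, J. W. (1961). Length of confidence intervals. \emph{J. Amer. Statist. Assoc.}
{\bf 56} 549--567.

\bibitem[Pr\'ekopa(1973)]{Prekopa1973}
Pr\'ekopa, A. (1973). On logarithmic concave measures and functions.
\emph{Acta Sci. Math. (Szeged)} {\bf 34} 335--343.

\bibitem[Samworth(2005)]{Samworth2005}
Samworth, R. (2005). Small confidence sets for the mean of a spherically symmetric
distribution. \emph{J. R. Stat. Soc. Ser. B} {\bf 67} 343--361.

\bibitem[Shinozaki(1989)]{Shinozaki1989}
Shinozaki, N. (1989). Improved confidence sets for the mean of a multivariate normal
distribution. \emph{Ann. Inst. Statist. Math.} {\bf 41} 331--346.

\bibitem[Stein(1955)]{Stein1955}
Stein, C. (1955). A necessary and sufficient condition for admissibility.
\emph{Ann. Math. Statist.} {\bf 26} 518--522.

\bibitem[Stein(1962)]{Stein1962}
Stein, C. (1962). Confidence sets for the mean of a multivariate normal distribution.
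\emph{J. R. Stat. Soc. Ser. B} {\bf 24} 265--296.

\bibitem[Tseng and Brown(1997)]{TB1997}
Tseng, Y.-L. and Brown, L. D. (1997). Good exact confidence sets for a multivariate
normal mean. \emph{Ann. Statist.} {\bf 25} 2228--2258.

\bibitem[Villani(2003)]{Villani2003}
Villani, C. (2003). \emph{Topics in Optimal Transportation}. Amer. Math. Soc.,
Providence, RI.

\bibitem[Yu and Hoff(2018)]{YH2018}
Yu, C. and Hoff, P. D. (2018). Adaptive multigroup confidence intervals with constant
coverage. \emph{Biometrika} {\bf 105} 319--335.
\end{thebibliography}

\end{document}
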